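\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\inter}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\ub}{\overline{u}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\ep}{\epsilon}

\title[The Optimal Homogenization Rate without Convexity]{The Optimal Rate of Homogenization for Nonconvex Hamilton-Jacobi Equations in an I.I.D. Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
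We determine the exact order of the worst-case homogenization error for coercive, nonconvex, first-order or viscous Hamilton-Jacobi equations whose Hamiltonian is a Lipschitz, monotone function of an i.i.d.\ uniform field. In every dimension $d\geq 2$, this order is $(\log\log\log(1/\ep))^{-1/d}$. Every such equation homogenizes at least this fast, and the rate is attained, on a set of slopes of measure bounded below, by Hamiltonians of the form $h(p)+V(y,\omega)$. The slow convergence is caused by successive generations of rare traps, each of which is built out of traps of the preceding generation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the speed at which nonconvex Hamilton-Jacobi equations homogenize in a medium without long-range correlations. Let $d\geq2$, let $\{\omega_z\}_{z\in\Z^d}$ be independent and uniformly distributed on $[0,1]$, and let $\xi:\R^d\to[0,1]$ be their multilinear interpolation. For $\nu\in[0,1]$, we consider
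\begin{equation}\label{cauchy}
\left\{\begin{array}{ll} u^\ep_t-\ep\nu\Delta u^\ep+F(Du^\ep,\xi(x/\ep))=0 & \textrm{on }\R^d\times(0,\infty),\\ u^\ep=u_0 & \textrm{on }\R^d\times\{0\},\end{array}\right.
\end{equation}
together with the approximate macroscopic problem for $v^\ep=v^\ep(\cdot\,;p)$,
\begin{equation}\label{macro}
\ep v^\ep-\nu\Delta v^\ep+F(p+Dv^\ep,\xi(y))=0\quad\textrm{on }\R^d.
\end{equation}
The function $F(p,s)$ is Lipschitz, coercive in $p$ and nondecreasing in $s$, with constants controlled by a number $\Lambda$, see (\ref{steady}). Nothing is assumed about the shape of its level sets.

Homogenization means that $-\ep v^\ep$ converges to a deterministic $\Hb(p)$, and that $u^\ep$ converges to the solution of
\begin{equation}\label{effective}
\ub_t+\Hb(D\ub)=0\ \textrm{ on }\R^d\times(0,\infty),\qquad \ub(\cdot,0)=u_0.
\end{equation}
We prove that the largest possible error in these limits is, up to constant factors,
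$$\ell(\ep):=\big(\log\log\log(1/\ep)\big)^{-1/d}.$$

\begin{thm}\label{main}
Let $d\geq2$ and $\nu\in[0,1]$.

\textup{(i)} Assume (\ref{steady}). There exist a Lipschitz function $\Hb$ and constants $C,\ep_0>0$, the constants depending only on $d$ and $\Lambda$, with the following property. For each $\ep<\ep_0$, with probability at least $1-\ep^2$, for all $|p|\leq\Lambda$ and all $\Lambda$-Lipschitz $u_0$,
\begin{equation}\label{upper}
\sup_{B_{1/\ep}}|\ep v^\ep(\cdot\,;p)+\Hb(p)|+\sup_{B_1\times[0,1]}|u^\ep-\ub|\leq C\ell(\ep).
\end{equation}
Almost surely, (\ref{upper}) holds for all sufficiently small $\ep$.

\textup{(ii)} There exists $c=c(d)>0$ such that, for each $\ep<c$, there are a function $F(p,s)=h(p)+V(s)$ satisfying (\ref{steady}) with $\Lambda=10$ and a set $Z\subset B_1$ of measure at least $c$ with the following property. With probability at least $1-\ep^2$, for every $p\in Z$ and $u_0(x)=p\cdot x$,
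\begin{equation}\label{lower}
\ep v^\ep(0;p)+\Hb(p)\geq c\,\ell(\ep)\quad\textrm{and}\quad u^\ep(0,1)-\ub(0,1)\geq c\,\ell(\ep).
\end{equation}
\end{thm}

The Hamiltonian in (ii) depends on $\ep$, although its structural constants and the law of the medium do not. The rate cannot be improved by letting the constants in (i) depend on the equation either.

\begin{cor}\label{fixed}
Let $\mu(\ep)\to0$ as $\ep\to0$, arbitrarily slowly. There are a single $F$ satisfying (\ref{steady}) with $\Lambda=10$, and sequences $\ep_k\to0$ and $p_k\in B_1$, such that (\ref{lower}) holds for $(\ep_k,p_k)$, with $\mu(\ep_k)$ in place of $c$, with probability at least $1-\ep_k^2$.
\end{cor}

We remark that the error is a bias and not a fluctuation, since the variance of $\ep v^\ep(0;p)$ is at most $C/\log(1/\ep)$ by Proposition \ref{variance}. We also remark that the proof of (i) uses both the monotonicity of $F$ in $s$ and the regularity of the law of $\omega_0$. We make no claim about arbitrary media with a finite range of dependence.

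The intuition is as follows. Fix a level $a$, and suppose that a convex set $Q$ of slopes has its boundary in the region where the large-scale Hamiltonian exceeds $a$. A rare ball on which $\xi$ is nearly maximal can then carry the tip of a conical supersolution, whose slopes run along $\partial Q$. We call this a trap. Once the scale is large enough for traps to be present, the valley enclosed by $\partial Q$ is filled up to the level $a$. Filling one valley may complete the convex rim of a second. A trap for the second valley then requires a trap for the first in each of many concentric annuli. If the first has probability $e^{-b}$, the number of relevant annuli is of order $b$, so the second has probability roughly $e^{-b^2}$. The $n$-th generation therefore appears at a scale which is triply exponential in $n$, and a bounded set of slopes has room for about $\eta^{-d}$ valleys of depth $\eta$. This gives $\ell(\ep)$. For the upper bound, we show by a topological argument that filling valleys and, symmetrically, levelling hills account for everything that can happen at large scales.

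In stationary ergodic media, the homogenization of convex equations is due to Souganidis \cite{S} and Rezakhanlou and Tarver \cite{RT}, and in the viscous case to Lions and Souganidis \cite{LS} and Kosygina, Rezakhanlou and Varadhan \cite{KRV}. Armstrong and Souganidis \cite{AS} treated level-set convex first-order equations. Our starting point is the work of Fehrman \cite{F}, who considered general nonconvex Hamiltonians and obtained the convergence of $-\ep v^\ep$ at those slopes which minimize the upper limit, or lie on the boundary of the convex hull of their sublevel set. Ergodicity does not suffice at the other slopes. Counterexamples were found by Ziliotto \cite{Z}, Feldman and Souganidis \cite{FS}, Feldman, Fermanian and Ziliotto \cite{FFZ} and, for quasiconvex viscous equations, Jin \cite{J}. Dimension one is different, see Armstrong, Tran and Yu \cite{ATY} and the references in \cite{J}.

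Under a finite range of dependence, algebraic rates were proved by Armstrong, Cardaliaguet and Souganidis \cite{ACS} for level-set convex first-order equations and by Armstrong and Cardaliaguet \cite{AC1} for convex viscous equations. It is also shown in \cite{ACS} that convergence on the flat spot may be arbitrarily slow if the law of the medium has a thin tail. No such effect is present here, as the law is fixed and uniform. Without convexity, homogenization in this setting has been obtained for positively homogeneous Hamiltonians by Armstrong and Cardaliaguet \cite{AC2}, for star-shaped sublevel sets in \cite{FS}, and for oriented differential games by Davini, Saona and Ziliotto \cite{DSZ}. Theorem \ref{main} needs none of these structural conditions, and it shows that no algebraic, logarithmic or doubly logarithmic rate survives their removal.

Several of our tools are borrowed. The variance bound combines Talagrand's inequality \cite{T,CEL} with the averaging argument of Benjamini, Kalai and Schramm \cite{BKS}, which was applied to convex Hamilton-Jacobi equations by Matic and Nolen \cite{MN}. The renormalization in Proposition \ref{renorm} is of a type that is standard in percolation, and Proposition \ref{error} is a variant of Evans' perturbed test function method \cite{Ev}. The fact that a localized defect can raise the minimum of a convex effective Hamiltonian appears in \cite{ACS} and in Achdou and Le Bris \cite{AL}. Iterated logarithms produced by nested rare events are familiar from bootstrap percolation, see Cerf and Cirillo \cite{CC}.

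Section 2 contains the notation and assumptions, and Section 3 the fluctuation estimate. In Section 4 we introduce contact points, the local objects in terms of which both bounds are proved. We show that contact points branch in Section 5, and we construct traps in Section 6. Part (i) of Theorem \ref{main} is proved in Section 7, and part (ii) and Corollary \ref{fixed} in Section 8. The appendix, Section 9, contains the gradient estimates.

\section{Preliminaries}

\subsection{Notation}

The open ball of radius $r$ about $x$ is $B_r(x)$, with $B_r=B_r(0)$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. We write $\Conv U$ and $\inter U$ for the convex hull and the interior of $U$. Positive constants $C$ and $c$ depend only on $d$ and $\Lambda$, and unnumbered ones may vary between occurrences. We set
$$\LL v:=-\nu\Delta v+F(Dv,\xi(y)).$$
Differential inequalities are understood in the viscosity sense, and we refer to \cite{CIL} for existence, stability and comparison.

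\subsection{The random medium}

The space $\Omega=[0,1]^{\Z^d}$ carries the completed product $\PP$ of Lebesgue measures, and
$$\xi(y)=\sum_{z\in\Z^d}\omega_z\prod_{i=1}^d(1-|y_i-z_i|)_+.$$
The field $\xi$ is $\Z^d$-stationary and $\sqrt d$-Lipschitz. Its restrictions to sets at mutual distance at least $2\sqrt d$ are independent.

We use Harris' inequality \cite{H}: if countably many events $E_i$ are all increasing, or all decreasing, in $\omega$, then $\PP(\bigcap E_i)\geq\prod\PP(E_i)$. We also use the Gaussian form of Talagrand's inequality, see \cite[inequality (6) and Corollary 3]{CEL}.

\begin{thm}\label{talagrand}
There is a universal $C$ such that, for the standard Gaussian measure on $\R^n$ and every Lipschitz $g$,
$$\Var g\leq C\sum_{i=1}^n\frac{\|\partial_ig\|_2^2}{1+\log(\|\partial_ig\|_2/\|\partial_ig\|_1)}.$$
\end{thm}

\subsection{The assumptions}

Throughout, $d\geq2$ and $\nu\in[0,1]$. For some $\Lambda\geq1$, the function $F:\R^d\times[0,1]\to\R$ satisfies
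\begin{equation}\label{lip}
|F(p,s)-F(q,s')|\leq\Lambda(|p-q|+|s-s'|),\quad |F(0,s)|\leq\Lambda,\quad s\mapsto F(p,s)\textrm{ is nondecreasing},
\end{equation}
and
\begin{equation}\label{coercive}
F(p,s)\geq\Lambda^{-1}|p|-\Lambda.
\end{equation}
We collect these in one hypothesis.
\begin{equation}\label{steady}
\textrm{Assume (\ref{lip}) and (\ref{coercive}).}
\end{equation}
Let $a_*=\Lambda(\Lambda+1)+1$, so that $|F|\leq a_*-1$ on $\Bb_\Lambda\times[0,1]$. Fix $R_0=R_0(\Lambda)\geq\Lambda$ such that $F(q,0)\geq a_*+1$ for $|q|\geq R_0-1$.

The substitution
\begin{equation}\label{symmetry}
v\mapsto-v,\qquad\omega\mapsto1-\omega,\qquad F(p,s)\mapsto-F(-p,1-s)
\end{equation}
exchanges subsolutions and supersolutions, and it preserves $\PP$ and (\ref{lip}). In Sections 4--6, coercivity enters only through the gradient bounds of Proposition \ref{basic}, which (\ref{symmetry}) also preserves. Each statement of those sections therefore has a mirror image, which we use freely.

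\section{The Approximate Macroscopic Problem}

We write $X_\ep(p,y)=-\ep v^\ep(y;p)$, so that $\LL(p\cdot y+v^\ep)=X_\ep(p,\cdot)$.

\begin{prop}\label{basic}
Assume (\ref{steady}), and let $0<\ep<1/2$. Then $F(p,0)\leq X_\ep(p,y)\leq F(p,1)$. The function $X_\ep$ is $\Lambda$-Lipschitz in $p$, nondecreasing in $\omega$, and $\Lambda$-Lipschitz in $\omega$ for the supremum norm. For $|p|\leq R_0$, we have $|Dv^\ep|\leq C$. If $|Du_0|\leq\Lambda$ and $|D^2u_0|\leq C/\ep$, then $|u^\ep_t|+|Du^\ep|\leq C$.
\end{prop}

The statements about $X_\ep$ follow directly from the comparison principle, and the gradient bounds are proved in the appendix. We next bound the fluctuations.

\begin{prop}\label{variance}
Assume (\ref{steady}). For $|p|\leq R_0$ and $0<\ep<1/2$, we have $\Var X_\ep(p,0)\leq C/\log(1/\ep)$.
\end{prop}

\begin{proof}
Let $m=\lceil\ep^{-1/2}\rceil$, and let $f$ be the average of $X_\ep(p,x)$ over $x\in\{1,\dots,m\}^d$. Since $|f-X_\ep(p,0)|\leq C\ep^{1/2}$, it suffices to bound, uniformly in $n$, the variance of $f_n=\E[f\,|\,\omega_z,\ |z|\leq n]$.

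By Proposition \ref{basic}, $\partial_zf_n\geq0$ and $\sum_z\partial_zf_n\leq\Lambda$ almost everywhere. For the same reason, the numbers
$$I_z=\E[X_\ep(p,0)\,|\,\omega_z=1]-\E[X_\ep(p,0)\,|\,\omega_z=0]$$
are nonnegative, with sum at most $\Lambda$. By stationarity, $\E\,\partial_zf_n=m^{-d}\sum_xI_{z-x}\leq\Lambda m^{-d}$.

Let $g$ be the composition of $f_n$, in each variable, with the Gaussian distribution function, which is $1$-Lipschitz. Then $\sum\|\partial_zg\|_2^2\leq\Lambda^2$ and $\sum\|\partial_zg\|_1^2\leq\Lambda^2m^{-d}$. We apply Theorem \ref{talagrand}, and separate the indices with $\|\partial_zg\|_2\geq m^{1/2}\|\partial_zg\|_1$ from the others. This gives $\Var f_n\leq C/\log m+Cm^{1-d}$.
\end{proof}

\section{The Contact Points}

We call $x$ an \emph{upper $(q,a,r)$-point} if there exists $v\in C(\Bb_r(x))$ with
$$\LL v\geq a\ \textrm{ on }B_r(x)\quad\textrm{and}\quad v(y)\geq v(x)+q\cdot(y-x)\ \textrm{ on }\Bb_r(x).$$
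A \emph{lower $(q,a,r)$-point} is defined by reversing both inequalities. For a closed set $Z\subset\R^d$, a $(Z,a,r)$-point is a $(q,a,r)$-point for some $q\in Z$. We put
$$\pi^+(Z,a,r)=\sup_{x\in\R^d}\PP\big(B_r(x)\textrm{ contains an upper }(Z,a,r)\textrm{-point}\big),$$
and define $\pi^-$ likewise with lower points. These events are projections of Borel subsets of Polish spaces, so they are measurable for the completed measure.

An upper point remains one when $a$ or $r$ decreases, or when $\omega$ increases. Whether $x$ is an upper $(q,a,r)$-point depends only on $\xi|_{B_r(x)}$. Testing with the affine function shows that
\begin{equation}\label{pointwise}
F(q,\xi(x))\geq a\quad\textrm{at every upper }(q,a,r)\textrm{-point }x.
\end{equation}
Finally, suppose that $\LL v\geq a$ on $B_r(x)$, that $\psi$ is smooth, and that $v-\psi$ attains its minimum over $\Bb_r(x)$ at $x$. By considering $v-\psi+q\cdot y$, we see that
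\begin{equation}\label{localize}
|D\psi-q|+|\Delta\psi|\leq t\ \textrm{ on }B_r(x)\quad\Longrightarrow\quad x\textrm{ is an upper }(q,a-\Lambda t,r)\textrm{-point}.
\end{equation}

The next two propositions pass between error estimates and the absence of contact points.

\begin{prop}\label{nocontact}
Assume (\ref{steady}). Let $0<\eta,\ep<1/2$ and $r\geq2\Lambda/(\eta\ep)$. If $X_\ep(q,\cdot)\leq a$ on $B_r(x)$, then $x$ is not an upper $(q,a+C\eta,r)$-point.
\end{prop}

\begin{proof}
The function $w=q\cdot y+v^\ep(y;q)-\eta\langle y-x\rangle$ satisfies $\LL w\leq a+C'\eta$. Suppose that $v$ makes $x$ an upper $(q,a+(C'+1)\eta,r)$-point. The oscillation of $v^\ep$ is at most $\Lambda/\ep$, so $v-w$ is smaller at $x$ than anywhere on $\partial B_r(x)$. This contradicts the comparison principle for a subsolution and a strict supersolution.
\end{proof}

\begin{prop}\label{error}
Assume (\ref{steady}). Let $\ep$ be small, $r=\ep^{-1/2}$, $\gamma=\ep^{1/8}$ and $|p|\leq\Lambda$.

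\textup{(i)} If $B_{r^4}$ contains no upper $(p,a,r)$-point, then $X_\ep(p,\cdot)\leq a+C\gamma$ on $B_{1/\ep}$.

\textup{(ii)} Let $u_0$ and $G$ be $\Lambda$-Lipschitz, with $|G|\leq a_*$ on $\Bb_\Lambda$, and let $w$ solve $w_t+G(Dw)=0$ with $w(\cdot,0)=u_0$. If $B_{r^4}$ contains no upper $(q,G(q),r)$-point with $|q|\leq\Lambda$, then $u^\ep\geq w-C\gamma$ on $B_1\times[0,1]$. If $u_0(x)=p\cdot x$, the hypothesis is needed only for $q=p$.
\end{prop}

\begin{proof}
For (i), fix $x_0\in B_{1/\ep}$ and let $x$ minimize $v^\ep+\gamma\langle\cdot-x_0\rangle$. Then $X_\ep(p,x)\geq X_\ep(p,x_0)$ and $|x-x_0|\leq C/(\ep\gamma)$, so $x\in B_{r^4}$. On $B_r(x)$ we have $X_\ep(p,\cdot)\geq X_\ep(p,x_0)-C\ep r$. By (\ref{localize}), $x$ is an upper $(p,X_\ep(p,x_0)-C\gamma,r)$-point, which proves (i).

For (ii), we may mollify $u_0$ at scale $\ep$, at a cost of $C\ep$. Then $u^\ep$ and $w$ are Lipschitz with constant $C$. For $\beta\in(0,1)$ to be chosen, consider for $x,y\in\R^d$ and $t,s\geq0$
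$$\Phi=u^\ep(x,t)-w(y,s)+\gamma^{-1}\big(|x-y|^2+|t-s|^2\big)+\gamma\langle x\rangle+\gamma t^2+\beta t.$$
Its minimum is attained at a point $(x,t,y,s)$ with $|x-y|+|t-s|\leq C_1\gamma$ and $|x|\leq C\gamma^{-2}$.

Suppose that $t\geq(C_1+1)\gamma$, so that $s>0$. Put $q=2(y-x)/\gamma$. Then $|q|\leq\Lambda$, with $q=p$ in the case of linear data, and the equation for $w$ gives $2(s-t)/\gamma+G(q)\leq0$. With $(y,s)$ frozen, write $\Phi=u^\ep-\Psi$. Let $\tau=C_2\ep^{1/2}/\gamma$. On $\Bb_{\ep r}(x)\times[t-\tau,t+\tau]$ we have
$$|D\Psi-q|+\ep|\Delta\Psi|\leq C\gamma\quad\textrm{and}\quad\Psi_t\leq-G(q)-\beta+C\gamma.$$
For $z\in\Bb_r(x/\ep)$, define
$$v(z)=q\cdot z+\ep^{-1}\min_{|t'-t|\leq\tau}\Big((u^\ep-\Psi)(\ep z,t')+\gamma\tau^{-1}(t'-t)^2\Big).$$
The expression being minimized is at most $\min\Phi+C\ep^{1/2}$ at $t'=t$, and at least $\min\Phi+\gamma\tau$ at $t'=t\pm\tau$. For $C_2$ large, the minimum is thus attained in the open interval. Any test function touching $v$ from below therefore yields one touching $u^\ep$ from below, and (\ref{cauchy}) gives $\LL v\geq G(q)+\beta-C_3\gamma$. Moreover, $v-q\cdot z$ is minimal at $x/\ep\in B_{r^4}$. This contradicts the hypothesis if $\beta=C_3\gamma$.

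With this choice, $t\leq C\gamma$, and hence $\min\Phi\geq-C\gamma$. We conclude by evaluating $\Phi$ on the diagonal.
\end{proof}

\section{The Branching of Contact Points}

The following deterministic statement is used for both halves of Theorem \ref{main}. It says that a contact point forces a second one at a comparable distance, unless its slope is enclosed by a convex surface avoiding the set of slopes under consideration.

\begin{prop}\label{branch}
Assume (\ref{lip}). There exists $C_0\geq1$ with the following property. Let $a\in\R$ and $T=\{q: F(q,1)\leq a\}$. Let $Z$ be closed, with $Z\setminus T$ contained in a ball of radius $\rho$, and let $q_0\in Z$. Suppose that
\begin{equation}\label{escape}
\textrm{every compact convex set $Q$ with $q_0\in Q$ and $\partial Q\cap Z=\emptyset$ meets $T$.}
\end{equation}
Let $0<t\leq\rho$, $K=\exp(C_0(\rho/t)^d)$, $r\geq K$ and $a'>a$. If $x$ is an upper $(q_0,a'+C_0t,r)$-point, then there is an upper $(Z,a',r/K)$-point $y$ with $10r/K\leq|y-x|\leq r$.
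\end{prop}

\begin{proof}
Set $Q_0=\{q_0\}$. Given $q_0,\dots,q_{k-1}\in Z$, let $Q_k=\Conv\bigcup_{i<k}\Bb_{t/2}(q_i)$. If $Q_k$ meets $T$, stop and put $n=k$. Otherwise (\ref{escape}) provides $q_k\in\partial Q_k\cap Z$. If $n>1$, the points $q_0,\dots,q_{n-1}$ lie in $Z\setminus T$ and are $t/2$-separated. Hence $n\leq(5\rho/t)^d$, and $K\geq10\cdot8^n$ for $C_0$ large. Put $\sigma=10r/K\geq10$ and $r_k=2^{-k}r$, and note that $n\sigma\leq r_n/4$.

Translate $x$ to the origin, and let $v$ be the associated supersolution, with $v(0)=0$. Suppose that no point $y$ as in the statement exists. We claim that, for $0\leq k\leq n$,
\begin{equation}\label{growth}
v(y)\geq q\cdot y-kt\sigma\quad\textrm{for all }y\in\Bb_{r_k}\textrm{ and }q\in Q_k.
\end{equation}
This holds for $k=0$. Assume it for some $k<n$, and let
$$\psi(y)=q_k\cdot y+t|y|(1-|y|/r_k).$$
Suppose that the minimum of $v-\psi$ over $\Bb_{r_k}$ is less than $-(k+1)t\sigma$, and let $y$ attain it. Then (\ref{growth}) forces $|y|(1-|y|/r_k)>\sigma$, so that $\sigma<|y|<r_k-\sigma$. On $B_{\sigma/2}(y)$ we have $|D\psi-q_k|+|\Delta\psi|\leq Ct$. By (\ref{localize}), $y$ is an upper $(q_k,a',\sigma/2)$-point if $C_0$ is large, which we have excluded. Therefore
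$$v(y)\geq q_k\cdot y+\tfrac t2|y|-(k+1)t\sigma\quad\textrm{on }\Bb_{r_{k+1}}.$$
This is (\ref{growth}) at step $k+1$ for $q\in\Bb_{t/2}(q_k)$. It also holds for $q\in Q_k$, and so for all $q\in Q_{k+1}$ by convexity.

Now choose $q\in Q_n\cap T$. By (\ref{growth}), the function $v-q\cdot y+t|y|^2/r_n$ is positive on $\partial B_{r_n}$, and it vanishes at the origin. It thus has an interior minimum, at which we obtain $a'+C_0t\leq F(q,1)+Ct\leq a+Ct$. This is impossible for $C_0\geq C$.
\end{proof}

We call a closed set $Z$ \emph{upper admissible} at level $a$ if (\ref{escape}) holds for every $q_0\in Z$. It is \emph{lower admissible} if the same is true with $T=\{q:F(q,0)\geq a\}$. For admissible sets, an estimate at one scale propagates to all larger scales.

\begin{prop}\label{renorm}
Assume (\ref{lip}). There exists $C_1$ with the following property. Let $Z$ be upper admissible at level $a$, with $Z\setminus T\subset B_{R_0}$. Let $a'>a$, $0<\eta<1/2$, $r_0\geq3d$ and $A\geq1$. If $\pi^+(Z,a',r_0)\leq\exp(-C_1\eta^{-d})$, then
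$$\pi^+(Z,a'+2C_0\eta,r)\leq r^{-A}\quad\textrm{whenever}\quad\log r\geq(A\eta^{-1}\log r_0)^C.$$
\end{prop}

\begin{proof}
For $k\geq0$, let $t_k=\eta(k+1)^{-2}$, $K_k=\exp(C_0(R_0/t_k)^d)$ and $r_{k+1}=K_kr_k$. Let $a_0=a'$ and $a_{k+1}=a_k+C_0t_k$, so that $a_k\leq a'+2C_0\eta$. Write $\pi_k=\pi^+(Z,a_k,r_k)$.

By Proposition \ref{branch}, an upper $(Z,a_{k+1},r_{k+1})$-point in $B_{r_{k+1}}(x)$ produces two upper $(Z,a_k,r_k)$-points in $B_{2r_{k+1}}(x)$ at distance at least $10r_k$, one of them being the point itself. Cover this ball by $CK_k^d$ balls of radius $r_k$. The two points lie in balls whose centers are at least $8r_k$ apart, and the events for two such balls are independent. Hence $\pi_{k+1}\leq CK_k^{2d}\pi_k^2$. For $C_1$ large, it follows that
$$2^{-k}\log\pi_k\leq\log\pi_0+C\eta^{-d}\sum_{j\geq0}2^{-j}(j+1)^{2d}\leq-1.$$

Let $Y=A\eta^{-1}\log r_0\geq2$, so that $\log r_{k+1}\leq CY^d(k+1)^{2d+1}$. For $r_k\leq r<r_{k+1}$, a covering gives $\pi^+(Z,a'+2C_0\eta,r)\leq Cr^d\exp(-2^k)$. This is at most $r^{-A}$ once $k\geq k_0:=\lceil C\log Y\rceil$, and $\log r_{k_0}\leq Y^C$.
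\end{proof}

\section{The Traps}

We say that a closed set $Z$ is \emph{lower $(a,A,B)$-protected} if
$$\pi^-(Z,a,r)\leq1-e^{-B}\ \textrm{ for all }r\geq1,\qquad\textrm{and}\qquad\pi^-(Z,a,r)\leq r^{-A}\ \textrm{ for all }r\geq e^B.$$
Upper protection is defined with $\pi^+$. The first condition records the cost of excluding contact points at scales where they may still be typical. It is the reason that $B$ grows only polynomially in the next proposition.

\begin{prop}\label{trap}
Assume (\ref{lip}). Let $0<t\leq c$, $A\geq24d$ and $B\geq\max(A,t^{-4d})$, and let $Z$ be lower $(a,A,B)$-protected. Let $Q\subset\Bb_{R_0}$ be compact and convex, with
$$\partial Q\subset Z\quad\textrm{and}\quad F(\cdot,1)\geq a\ \textrm{ on }Q.$$
Then $Z\cup Q$ is lower $(a-Ct,A/4,B^3)$-protected.
\end{prop}

\begin{proof}
We call $x_0$ a \emph{trap of range $L$} if
\begin{enumerate}
\item[(a)] $\xi\geq1-t$ on $B_{t^{-2}}(x_0)$, and
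\item[(b)] no $y$ with $t^{-2}\leq|y-x_0|\leq L$ is a lower $(Z,a,t^2|y-x_0|)$-point.
\end{enumerate}
This is an increasing event.

\emph{Step 1. There are $c_1$ and $C_2$ such that, if $r\geq t^{-4}$ and $x_0$ is a trap of range $r$, then $B_{c_1tr}(x_0)$ contains no lower $(Q,a-C_2t,r)$-point.}

Translate $x_0$ to the origin. Let $S(y)=\max_{q\in Q}q\cdot y$, let $m(y)=(|y|^2+t^{-4})^{1/2}$, and let $\zeta$ be a smooth, even probability density supported in $B_1$. Define
$$\psi(y)=\int S(y+tm(y)z)\zeta(z)\,dz+tm(y),\qquad\bar q(y)=\int DS(y+tm(y)z)\zeta(z)\,dz.$$
Then $\bar q(y)\in Q$, and Jensen's inequality gives $S+tm\leq\psi\leq Cm$. Differentiating once under the integral, and placing the second derivative on the kernel, we find
\begin{equation}\label{psi}
|D\psi-\bar q|\leq Ct\quad\textrm{and}\quad|D^2\psi|\leq\frac{C}{tm}\leq Ct.
\end{equation}
Since $DS(w)\cdot w=S(w)$, we also have $\bar q(y)\cdot y\geq S(y)-Ctm(y)$. Consequently,
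\begin{equation}\label{rim}
\dist(D\psi(y),\partial Q)\leq Ct\quad\textrm{for }|y|\geq t^{-2}.
\end{equation}

Suppose that $x\in B_{c_1tr}$ is a lower $(q,a-C_2t,r)$-point with $q\in Q$, and let $v$ be the associated subsolution. Let $y$ maximize $v-\psi$ over $\Bb_r(x)$. Comparing the values at $y$ and $x$ gives
$$t|y|\leq\psi(y)-q\cdot y\leq\psi(x)-q\cdot x\leq C(c_1tr+t^{-2}).$$
For $c_1$ and $t$ small, $|x|$ and $|y|$ are therefore at most $r/4$. If $|y|<t^{-2}$, then (a) and (\ref{psi}) give $\LL\psi(y)\geq a-Ct$, which contradicts the subsolution inequality for $C_2$ large. If $|y|\geq t^{-2}$, then (\ref{psi}) and (\ref{rim}) provide $q'\in\partial Q$ with $|D\psi-q'|+|\Delta\psi|\leq Ct$ on $B_{t^2|y|}(y)$. By the mirror image of (\ref{localize}), this contradicts (b) for $C_2$ large.

\emph{Step 2. Each $x_0$ is a trap of infinite range with probability at least $\exp(-Ct^{-2d}B^2)$.}

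Condition (a) has probability at least $t^{Ct^{-2d}}$. For each $s=2^k\geq1$, cover the annulus $\{s\leq t^2|y-x_0|<2s\}$ by $Ct^{-2d}$ balls of radius $s$. Condition (b) holds if none of these balls contains a lower $(Z,a,s)$-point. At most $3B$ values of $s$ are less than $e^B$, and the product of $1-s^{-A}$ over the others is at least $1/2$. The claim follows from Harris' inequality.

\emph{Step 3. The bound at all scales.}

Fix a ball $B_r(x)$. Suppose first that $1\leq r\leq t^{-4}$. By the mirror image of (\ref{pointwise}), the event that $\xi\geq1-t$ on the ball excludes lower $(Q,a-C_2t,r)$-points from it. This event has probability at least $e^{-B^2}$. If $r\geq t^{-4}$, cover the ball by $Ct^{-d}$ balls of radius $c_1tr/2$, which we call small balls. By Step 1, it suffices that each small ball contain a trap of range $r$. By Step 2, this has probability at least $\exp(-Ct^{-3d}B^2)$. In either case, Harris' inequality shows that lower $(Z\cup Q,a-C_2t,r)$-points are absent with probability at least $\exp(-Ct^{-3d}B^2-B)\geq e^{-B^3}$.

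\emph{Step 4. The bound at large scales.}

Let $r\geq e^{B^3}$. The probability in Step 2 is then at least $r^{-1/10}$. Each small ball contains at least $r^{1/3}$ points at mutual distance at least $10\sqrt r$, and the events that these are traps of range $\sqrt r$ are independent. So every small ball contains such a trap, except with probability $Ct^{-d}\exp(-r^{1/5})$. Since $r^{1/3}\geq e^B$, the ball $B_{3r}(x)$ contains no lower $(Z,a,r^{1/3})$-point, except with probability $Cr^{d-A/3}$.

Outside these two exceptional events, the traps have range $r$, because $t^2\sqrt r\geq r^{1/3}$. By Step 1, $B_r(x)$ then contains no lower $(Z\cup Q,a-C_2t,r)$-point. Since $24d\leq A\leq\log r$, the two probabilities add up to at most $r^{-A/4}$.
\end{proof}

\section{The Upper Bound}

We now prove that, at a given level, every slope is protected on at least one side. The assumption $d\geq2$ enters through the connectedness of the boundary of a convex body.

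\begin{prop}\label{dichotomy}
Assume (\ref{steady}), and let $0<\eta\leq c$. There exists $B_*$ with $\log\log B_*\leq C\eta^{-d}$ such that, for all but finitely many $a\in[-a_*,a_*]$, we can write $\R^d=\mathcal A\cup\mathcal B$, where $\mathcal A$ is upper $(a+C\eta,100d,B_*)$-protected and $\mathcal B$ is lower $(a-C\eta,100d,B_*)$-protected.
\end{prop}

\begin{proof}
\emph{Step 1. The initial scale.}
Define $\ep_1$ by $\log(1/\ep_1)=\exp(C_3\eta^{-d})$, and put $r_0=2\Lambda/(\eta\ep_1)$ and $G(q)=\E X_{\ep_1}(q,0)$. Then $G$ is $\Lambda$-Lipschitz and $F(\cdot,0)\leq G\leq F(\cdot,1)$. We apply Proposition \ref{variance} and Chebyshev's inequality on a net of $C\eta^{-d}$ slopes and $C\eta^{-2d}$ lattice points, and then use the Lipschitz bounds of Proposition \ref{basic}. For $C_3$ large and every $x$, this gives
\begin{equation}\label{initial}
\PP\Big(\sup_{q\in\Bb_{R_0}}\sup_{B_{2r_0}(x)}|X_{\ep_1}(q,\cdot)-G(q)|>\eta\Big)\leq\frac{C\eta^{-3d-2}}{\log(1/\ep_1)}\leq\exp(-C_1\eta^{-d}).
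\end{equation}

\emph{Step 2. The cells.}
Let $\tilde G$ be the piecewise affine interpolation of $G$ on the standard triangulation with vertices $\eta\Z^d$, so that $|\tilde G-G|\leq C\eta$. We exclude the finitely many $a\in[-a_*,a_*]$ which are values of $G$ at vertices. Then $\{\tilde G=a\}$ is a compact piecewise linear hypersurface without boundary, possibly empty. We call the closures of the components of $\{\tilde G<a\}$ \emph{low cells}, and those of $\{\tilde G>a\}$ \emph{high cells}. Each cell contains a vertex. Exactly one cell is unbounded, it is high, and all the others lie in $B_{R_0}$. There are thus at most $N:=\lceil C\eta^{-d}\rceil$ cells.

By the Jordan--Brouwer theorem, each bounded cell $E$ has an outer boundary $\Sigma(E)$. This is a component of $\{\tilde G=a\}$ which bounds a compact region $\hat E\supset E$ with connected complement. The cell on the other side of $\Sigma(E)$ has the opposite type and contains $\Sigma(E)$. We call it the \emph{parent} of $E$. The regions $\hat E$ are pairwise nested or disjoint, and $E\subset\hat E'$ if the parent $E'$ is bounded. Since $E\subset\Conv\Sigma(E)$, a convex set which contains the parent of $E$ also contains $E$.

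A finite union of admissible sets is admissible. Hence there is a largest union $Z^-$ of low cells which is upper admissible at level $a$, and a largest union $Z^+$ of high cells which is lower admissible at level $a$. The unbounded cell is vacuously admissible, so it belongs to $Z^+$.

Put $A=100d\cdot4^N$ and $t=\eta/N$. On $Z^-$ we have $G\leq a+C\eta$. By (\ref{initial}) and Propositions \ref{nocontact} and \ref{renorm}, there is $R\geq\max(A,1/t)$, with $\log\log R\leq C\eta^{-d}$, such that $\pi^+(Z^-,a+C\eta,r)\leq r^{-A}$ for $r\geq R$. For $r\leq R$, we use (\ref{pointwise}) and $F(\cdot,0)\leq G$. The event that $\xi\leq\eta$ on $B_r(x)$ excludes upper $(Z^-,a+C\eta,r)$-points from this ball, and its probability is at least $\eta^{CR^d}$. Thus $Z^-$ is upper $(a+C\eta,A,B)$-protected with $B=R^{4d}$. In the same way, $Z^+$ is lower $(a-C\eta,A,B)$-protected. Here, slopes outside $B_{R_0}$ have no lower points at levels below $a_*+1$.

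\emph{Step 3. The remaining cells.}
We start from $\mathcal A=Z^-$ and $\mathcal B=Z^+$, and enlarge these sets by the following moves. A compact convex set $Q\subset\Bb_{R_0}$ may be added to $\mathcal B$ if $\partial Q\subset\mathcal B$ and $F(\cdot,1)>a$ on $Q$. It may be added to $\mathcal A$ if $\partial Q\subset\mathcal A$ and $F(\cdot,0)<a$ on $Q$. A cell is \emph{settled} if it is one of the cells forming $Z^-$ or $Z^+$, or if it lies in one of the sets added so far. We claim that, as long as there is an unsettled cell, some move settles a new cell.

Call an unsettled cell \emph{outermost} if it does not lie in $\hat E$ for any other unsettled cell $E$. Every unsettled cell lies in $\hat E$ for an outermost $E$. The parent of an outermost cell is settled. This parent cannot lie in an added convex set, since the cell itself would then be settled. Therefore
\begin{equation}\label{parent}
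\textrm{the parent of an outermost cell is one of the cells forming $Z^-$ or $Z^+$.}
\end{equation}

Suppose that some outermost cell is low, and let $Y$ be the union of all the outermost low cells. By maximality, $Z^-\cup Y$ is not upper admissible. So there is a compact convex $Q$ which meets $Z^-\cup Y$ and satisfies
$$\partial Q\cap(Z^-\cup Y)=\emptyset\quad\textrm{and}\quad F(\cdot,1)>a\ \textrm{ on }Q.$$
These properties survive intersection with $\Bb_{R_0}$, so we may assume that $Q\subset\Bb_{R_0}$. Since $Z^-$ is admissible, $Q$ does not meet $Z^-$. Hence $Q$ contains an outermost low cell $E_0$ in its interior.

First, $Q\cap\mathcal A=\emptyset$. Otherwise, let $P$ be the earliest set added to $\mathcal A$ which meets $Q$. Then $Q$ misses $\partial P$, so $Q\subset P$, and $E_0$ would be settled.

Second, $\partial Q$ meets no unsettled cell. Otherwise it meets $\hat E$ for an outermost $E$. If $E$ is low, then $\Sigma(E)\subset Y$. If $E$ is high, then $\Sigma(E)\subset Z^-$ by (\ref{parent}). In both cases the connected set $\partial Q$ misses $\Sigma(E)$, so it lies in $\inter\hat E$. The complement of $\inter\hat E$ is connected and unbounded, and therefore $E_0\subset Q\subset\inter\hat E$. In particular $E\neq E_0$, which contradicts the fact that $E_0$ is outermost.

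It follows that $\partial Q\subset\mathcal B$. We may therefore add $Q$ to $\mathcal B$, which settles $E_0$. The case of an outermost high cell is symmetric. There, $Q\subset\{F(\cdot,0)<a\}\subset B_{R_0}$ holds automatically. This proves the claim.

After at most $N$ moves, $\mathcal A\cup\mathcal B=\R^d$. We apply Proposition \ref{trap}, or its mirror image, at each move. The levels change by at most $CNt=C\eta$ in total, and the exponent stays at least $4^{-N}A=100d$. The last parameter is at most $B_*=B^{3^N}$, and $\log\log B_*=N\log3+\log\log B\leq C\eta^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Fix a small $\eta$. Choose levels $a_0<\dots<a_m$ allowed in Proposition \ref{dichotomy}, with gaps at most $\eta$, $m\leq C/\eta$, $a_0\leq-a_*+\eta$ and $a_m\geq a_*-\eta$. Let $\mathcal A_i$ and $\mathcal B_i$ be the corresponding sets, and let $|q|\leq\Lambda$. Affine functions show that every point is an upper $(q,F(q,0),r)$-point and a lower $(q,F(q,1),r)$-point. Hence $q\notin\mathcal A_0$ and $q\notin\mathcal B_m$. There is thus an index $i$ with $q\in\mathcal B_i\cap\mathcal A_{i+1}$, and we put $G_\eta(q)=a_i$.

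Let $n\geq e^{B_*}$ be an integer. Except with probability $C\eta^{-1}n^{3d-100d}\leq(n+1)^{-4}$, the ball $B_{(n+1)^4}$ contains no upper $(q,G_\eta(q)+C\eta,n)$-point and no lower $(q,G_\eta(q)-C\eta,n)$-point with $|q|\leq\Lambda$. On this event, Proposition \ref{error} applies to every $\ep$ with $n\leq\ep^{-1/2}\leq n+1$.

Part (i) of that proposition and its mirror image give
$$\limsup_{\ep\to0}|\E X_\ep(q,0)-G_\eta(q)|\leq C\eta.$$
As $\eta$ is arbitrary, $\Hb(q)=\lim_{\ep\to0}\E X_\ep(q,0)$ exists, and $|\Hb-G_\eta|\leq C\eta$ on $\Bb_\Lambda$. Since $\Lambda$ may be increased in (\ref{steady}), the limit exists for every $q\in\R^d$. It is $\Lambda$-Lipschitz by Proposition \ref{basic}.

Finally, for large $n$, take $\eta=C(\log\log\log n)^{-1/d}$, with $C$ so large that $e^{B_*}\leq n$. Proposition \ref{error} and its mirror image, with $G=\Hb\pm C\eta$, give (\ref{upper}) for all $\ep$ with $n\leq\ep^{-1/2}\leq n+1$, outside an event of probability $(n+1)^{-4}\leq\ep^2$. The almost sure statement follows from the Borel--Cantelli lemma.
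\end{proof}

\section{The Lower Bound}

We construct a chain of valleys which can only be filled one after another. In this section $\Lambda=10$, so all constants depend on $d$ alone.

Let $W\subset B_1$ be a ball of radius $\sigma$, and let $0<\rho\leq c\sigma$. Choose distinct points $z_0,\dots,z_n$ of the lattice $\frac32\rho\Z^d$, with
\begin{equation}\label{length}
n\geq c(\sigma/\rho)^d,
\end{equation}
such that $z_i$ and $z_j$ are nearest neighbors exactly when $|i-j|=1$, and such that the balls $D_j=\Bb_\rho(z_j)$ lie in $W$. To obtain them, take a nearest-neighbor path which visits each point of a cube in $3\rho\Z^d$ once, and insert the midpoints of its edges. Two of the balls intersect only if they are consecutive. Define
$$D=\bigcup_{j=0}^nD_j,\qquad\Gamma=D_0\cup\bigcup_{j=1}^n(\partial D_j\setminus\inter D_{j-1}),$$
and, for $1\leq j\leq n$, the crescents
$$U_j=\{q:\ |q-z_j|\leq0.99\rho,\ |q-z_{j-1}|\geq1.01\rho\}.$$
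Each $U_j$ is connected. Put $\lambda=\rho/100$, so that $\dist(U_j,\Gamma)\geq\lambda$. For a constant $\theta=\theta(d)\in(0,1)$ to be fixed below, let
$$g(p,s)=(\lambda-\dist(p,\Gamma))_+-\min(\lambda,\dist(p,D))+\frac\lambda\theta(s-1+\theta)_+.$$
We assume that
\begin{equation}\label{example}
F\textrm{ satisfies (\ref{steady}) with }\Lambda=10,\quad\textrm{and}\quad F=g\ \textrm{ on }W\times[0,1].
\end{equation}

\begin{prop}\label{filled}
Assume (\ref{example}). Then $\Hb=\lambda$ on $U_1\cup\dots\cup U_n$.
\end{prop}

\begin{proof}
On the crescents, $\Hb\leq F(\cdot,1)=\lambda$. On $\Gamma$ we have $F\geq\lambda$, so there are no lower $(\Gamma,\lambda-t,r)$-points for any $t>0$. Thus $\Gamma$ is lower $(\lambda-t,100d\cdot4^n,B)$-protected for every $B$. We have $D_0\subset\Gamma$, $\partial D_j\subset\Gamma\cup D_{j-1}$, and $F(\cdot,1)\geq\lambda$ on $D$. Applying Proposition \ref{trap} to $D_1,\dots,D_n$ in turn, we find that $D$ is lower $(\lambda-Cnt,100d,B')$-protected for some $B'$. By the mirror image of Proposition \ref{error}(i), $\Hb\geq\lambda-Cnt$ on $D$. Let $t\to0$.
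\end{proof}

The next proposition shows that the valley $U_j$ has no usable convex rim until $U_{j-1}$ has been filled.

\begin{prop}\label{geometry}
Assume (\ref{example}), and let $2\leq j\leq n$. If a compact convex set $Q$ meets $U_j$, and $\partial Q$ misses $U_j\cup U_{j-1}$, then $Q$ contains a point $q$ with $F(q,1)=0$.
\end{prop}

\begin{proof}
By connectedness, $U_j\subset Q$. The two spheres which bound $U_j$ meet in a $(d-2)$-sphere. Its center lies on the segment $[z_j,z_{j-1}]$, at distance $2.29\rho/3<0.99\rho$ from $z_{j-1}$ and at least $\frac32\rho$ from $z_{j-2}$. This center belongs to both $\Conv U_j$ and $U_{j-1}$. Hence $U_{j-1}\subset Q$ as well.

Choose a signed coordinate vector $e$ orthogonal to $z_j-z_{j-1}$, with $z_{j-1}+\frac32\rho e\neq z_{j-2}$. Then $z_j+\frac34\rho e\in U_j$ and $z_{j-1}+\frac34\rho e\in U_{j-1}$. The midpoint $q\in Q$ of these points is the center of a square of the lattice. Its distance to every lattice point is at least $\frac34\sqrt2\rho>1.06\rho$. Thus $\dist(q,\Gamma)\geq\dist(q,D)>\lambda$, and $F(q,1)=0$.
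\end{proof}

We write $Z_j=U_j\cup\dots\cup U_n$.

\begin{prop}\label{slow}
There are constants $b_0>1$ and $\theta\in(0,1)$ with the following property. Assume (\ref{example}), and put $b_j=b_0^{(3/2)^j}$ and $L_j=\exp(b_{j-1}/(8d))$. For $1\leq j\leq n$, a given unit ball contains an upper $(Z_j,\lambda/2,L_j)$-point with probability at most $e^{-b_j}$.
\end{prop}

\begin{proof}
Let $t_j=\lambda/(8C_0j^2)$, $a_1=\lambda/4$ and $a_{j+1}=a_j+C_0t_j$, so that $a_j<\lambda/2$. Let $K_j=\exp(C_0(3\rho/t_j)^d)$. Then $\log K_j\leq Cj^{2d}$, uniformly in $\rho$ and $\theta$. We prove the assertion by induction, with $a_j$ in place of $\lambda/2$.

By (\ref{pointwise}), an upper $(Z_1,a_1,L_1)$-point $x$ satisfies $\xi(x)>1-\theta$. A unit ball contains such a point with probability at most $C\theta$. Once $b_0$ has been fixed, we choose $\theta$ so that $C\theta\leq e^{-b_1}$.

Assume the assertion for some $j<n$. Let $s_i=(10K_j)^iL_j$, and let $M$ be the largest integer with $s_M\leq L_{j+1}$. If $b_0$ is large, then for every $j\geq1$
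$$M\geq\frac{b_j-b_{j-1}}{8d\log(10K_j)}-1\geq2b_j^{1/2}.$$
Suppose that $x\in B_1(x_0)$ is an upper $(q_0,a_{j+1},L_{j+1})$-point, with $q_0\in U_k$ and $k\geq j+1$. By Proposition \ref{geometry}, we may apply Proposition \ref{branch} with $Z=U_k\cup U_{k-1}\subset Z_j$, $a=0$, $a'=a_j$, $t=t_j$, and each of the radii $s_1,\dots,s_M$. We find that each of the annuli
$$\{y:\ 100s_{i-1}-1\leq|y-x_0|\leq s_i+1\},\qquad1\leq i\leq M,$$
contains an upper $(Z_j,a_j,L_j)$-point. For $b_0$ large, the $L_j$-neighborhoods of these annuli are at mutual distance more than $2\sqrt d$, so the $M$ events are independent. By the induction hypothesis, each has probability at most $CL_{j+1}^de^{-b_j}\leq e^{-b_j/2}$. They all occur with probability at most $\exp(-Mb_j/2)\leq e^{-b_{j+1}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\ep$ be small and $r=\ep^{-1/2}$, and define $j\geq1$ by $L_j\leq r<L_{j+1}$. Then $j\leq C\log\log\log(1/\ep)$. Take $\rho=c\sigma\ell(\ep)$, with $c$ so small that (\ref{length}) gives $n\geq2j$. The set $Z=Z_j$ then has measure at least $c\sigma^d$.

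Assume (\ref{example}). By Proposition \ref{slow}, $B_{r^4}$ contains an upper $(Z,\lambda/2,r)$-point with probability at most
$$CL_{j+1}^{4d}e^{-b_j}=CL_{j+1}^{-4d}\leq\ep^2.$$
Outside this event, we apply Proposition \ref{error} with $a=\lambda/2$ and $G\equiv\lambda/2$. For all $p\in Z$ and $u_0(x)=p\cdot x$, it gives
$$\ep v^\ep(0;p)\geq-\lambda/2-C\ep^{1/8}\quad\textrm{and}\quad u^\ep(0,1)\geq-\lambda/2-C\ep^{1/8}.$$
By Proposition \ref{filled}, $\Hb(p)=\lambda$ and $\ub(0,1)=-\lambda$. If $\ep$ is small depending on $d$ and $\sigma$, both errors in (\ref{lower}) are therefore at least
\begin{equation}\label{final}
\lambda/4=c\sigma\ell(\ep).
\end{equation}
It remains to take $W=B_1$ and $F(p,s)=g(p,s)+(|p|-2)_+$. This function has the form $h(p)+V(s)$, and it satisfies (\ref{example}) as soon as $\lambda\leq\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fixed}]
Choose balls $W_k$ of radii $\sigma_k$ whose doubles are disjoint and contained in $B_1$. Let $\chi_k:\R^d\to[0,1]$ be $\sigma_k^{-1}$-Lipschitz, equal to one on $W_k$, and zero outside its double. Choose $\ep_k\to0$ so small that the preceding proof applies in $W_k$ and $\mu(\ep_k)\leq c\sigma_k$, with $c$ as in (\ref{final}). Let $g_k$ and $\lambda_k$ be the corresponding function and height. We may assume that $\lambda_k\leq\min(\theta,\sigma_k)$. Since $|g_k|\leq2\lambda_k$, the function
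$$F(p,s)=\sum_k\chi_k(p)g_k(p,s)+(|p|-2)_+$$
satisfies (\ref{example}) for every $k$. The conclusion follows from (\ref{final}).
\end{proof}

\section{Appendix}

We prove the gradient bounds in Proposition \ref{basic} by Bernstein's method.

\begin{proof}[Proof of the gradient bounds]
By stability, it suffices to obtain uniform bounds when $\nu>0$ and $F$, $\xi$ and $u_0$ have been mollified. The solutions are then smooth, with bounded derivatives. For $v=v^\ep$, the function $w=|Dv|^2/2$ satisfies
$$2\ep w-\nu\Delta w+\nu|D^2v|^2+D_pF\cdot Dw+F_s\,D\xi\cdot Dv=0.$$
There is a sequence of points along which $w\to\sup w$, $Dw\to0$ and $\limsup\Delta w\leq0$. Along this sequence, $\nu|D^2v|^2\leq C|Dv|+o(1)$. Since $\nu\leq1$ and $|\ep v|\leq C$, the equation gives
$$F(p+Dv,\xi)\leq C+\nu|\Delta v|\leq C+C|Dv|^{1/2}+o(1).$$
By (\ref{coercive}), $\sup w\leq C$.

For (\ref{cauchy}), the functions $u_0\pm Ct$ are a supersolution and a subsolution. Comparison and translation in time then give $|u^\ep_t|\leq C$. We repeat the argument for $v(y,t)=\ep^{-1}u^\ep(\ep y,\ep t)$ on $\R^d\times[0,T]$, where $w_t$ replaces $2\ep w$. Either $\sup w$ does not exceed its initial value, or the sequence can be chosen so that also $\liminf w_t\geq0$. In both cases $\sup w\leq C$, independently of $T$.
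\end{proof}

\end{document}
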